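\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title[Abstract isomorphisms onto groups with an invariant metric]{Abstract isomorphisms onto groups with an invariant metric, and Dye's theorem for simple C*-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\U}{\operatorname{U}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\Sep}{\operatorname{Sep}}

\begin{document}

\begin{abstract}
Let $G$ be a Polish group with a compatible bi-invariant metric. We prove that every abstract isomorphism from a completely metrizable or locally compact group onto $G$ is continuous modulo a hypocentral closed normal subgroup of $G$. If $G$ has no nontrivial subgroup of this kind, for instance if it is non-abelian and topologically simple, then it has only one Polish group topology.

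We use this to extend Dye's theorem from factors to all separable simple, and even prime, unital C*-algebras: the abstract unitary group determines the algebra up to isomorphism or anti-isomorphism.

For compact $G$ the exceptional subgroup is pronilpotent, and this is optimal. The free profinite group of countably infinite rank has a unique Polish group topology, whereas the free pro-$p$ group of that rank has $2^{2^{\aleph_0}}$ profinite ones.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Suppose that two topological groups are isomorphic as abstract groups. Must the isomorphism be continuous, and if not, how badly can continuity fail? For Banach algebras there is a general answer. Johnson~\cite{Jo} proved that every epimorphism of Banach algebras is continuous modulo the Jacobson radical of the target. One would like a principle of the same shape for groups:

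\medskip

\centerline{\it an isomorphism is continuous modulo a subgroup that is close to nilpotent.}

\medskip

The known results on the uniqueness of group topologies treat one family at a time. Compact connected semisimple groups were studied by van der Waerden~\cite{vdW}, Stewart~\cite{St} and Kallman~\cite{Ka}. Gartside and Peji\'c~\cite{GP} deduced from the work of Nikolov and Segal~\cite{NS} that a finitely generated profinite group has a unique Polish group topology. Braun, Hofmann and Kramer~\cite{BHK} unified and extended these results, and Bar-On~\cite[Proposition 34]{BO} proved that all automorphisms of free anabelian profinite groups are continuous. Dowerk and Thom~\cite{DT} obtained uniqueness for projective unitary groups of II$_1$ factors with separable predual. Chand and Robert~\cite{CR} obtained it for special unitary groups of C*-algebras that satisfy certain regularity conditions. The usual method is to describe small identity neighborhoods by words of bounded length, which requires detailed knowledge of the group.

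The lack of a general theorem is the obstacle in an old problem on operator algebras. In 1955 Dye~\cite{Dye} proved that, apart from some finite-dimensional cases, two factors with isomorphic unitary groups are isomorphic or anti-isomorphic. Is the same true for simple unital C*-algebras? Al-Rawashdeh, Booth and Giordano~\cite{ABG} gave a positive answer for Kirchberg algebras. For a class of simple AH-algebras they recovered the ordered $K_0$-group from the abstract unitary group, and the algebra from the topological one. Chand and Robert~\cite{CR} derived theorems of Dye's type for further classes from their continuity results. As far as we know, the general separable case has remained open.

In this paper we prove the above principle for all Polish groups with an invariant metric, and we use it to solve Dye's problem for separable algebras.

All topological groups are Hausdorff. A {\it Polish SIN group} is a separable group whose topology is given by a complete bi-invariant metric. Equivalently, it is a Polish group with a basis of conjugation-invariant identity neighborhoods~\cite{Kl}. All groups in the results quoted above, when second countable, are of this kind, apart from the noncompact Lie groups considered in~\cite{BHK}. A homomorphism $H\to G$ is {\it continuous modulo} a closed normal subgroup $S$ of $G$ if the composition $H\to G/S$ is continuous.

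\begin{definition}
An abstract group is {\it hypocentral} if its transfinite lower central series reaches the trivial subgroup. A topological group is {\it Fitting-free} if it has no nontrivial hypocentral closed normal subgroup.
\end{definition}

\begin{bigtheorem}\label{main}
Let $H$ be a completely metrizable or locally compact group, let $G$ be a Polish SIN group, and let $\varphi:H\to G$ be an abstract epimorphism with closed kernel. Then $\varphi$ is continuous modulo a hypocentral closed normal subgroup of~$G$.

If $G$ is Fitting-free, then $\varphi$ is continuous, and $G$ has only one Polish group topology. This holds in particular if $G$ is non-abelian and topologically simple.
\end{bigtheorem}

The competing topologies on $G$ are not assumed to be SIN. We derive Theorem~\ref{main} from a statement that involves no target group. An {\it invariant length function} on $H$ is a map $\ell:H\to[0,\infty)$ such that
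$$
\ell(1)=0,\qquad \ell(x^{-1})=\ell(x),\qquad \ell(xy)\leqslant\ell(x)+\ell(y),\qquad \ell(y^{-1}xy)=\ell(x).
$$
No relation between $\ell$ and the topology of $H$ is assumed. We set
$$
K_\ell=\{x\in H\mid \ell(x)=0\},\qquad N_\ell=\bigcap_{\varepsilon>0}\overline{\{x\in H\mid \ell(x)<\varepsilon\}}.
$$

\begin{bigtheorem}\label{length}
Let $\ell$ be an invariant length function on a completely metrizable or locally compact group $H$. If $L$ is a subgroup of $H$ with $L\subseteq\overline{K_\ell\,[L,N_\ell]}$, then $L\subseteq\overline{K_\ell}$. In particular, $N_\ell/\overline{K_\ell}$ is hypocentral.
\end{bigtheorem}

The proof adapts the method that Bogopolski and Corson~\cite[Sections 4 and 5]{BC} use for acylindrically hyperbolic targets. They choose witnesses $u_i$ of discontinuity one at a time, and solve the nested system $w_i=u_i^nw_{i+1}^{m_i}$ by completeness or compactness. Each equation increases a length in the target, whatever the unknown tail $w_{i+1}$ may be, so $w_1$ would have infinite length. We replace powers by products of commutators and run the estimate in the opposite direction. A commutator with a short element is short, again whatever the tail may be. Hence $w_1$ has length zero, although it can be placed near any prescribed point of $L$.

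Nested equations of this sort go back to Higman~\cite{Hi} and Dudley~\cite{Du}. The commutator estimate is van der Waerden's device~\cite{vdW}. The existence of a solution is an argument of Mittag-Leffler type, familiar from the theory of Banach algebras~\cite{Es}.

For a unital C*-algebra $A$, let $\U(A)$ be its unitary group with the norm topology, and let $\PU(A)$ be the quotient of $\U(A)$ by its center. We write $\mathbb T$ for the circle group. Recall that $A$ is {\it prime} if the product of two nonzero ideals is nonzero. Simple algebras are prime.

\begin{bigtheorem}\label{dye}
Let $A$ and $B$ be separable unital C*-algebras.
\begin{enumerate}
\item[(a)] The group $\PU(A)$ has only one Polish group topology.
\item[(b)] If $A$ and $B$ are prime, then $\U(A)$ and $\U(B)$ are isomorphic as abstract groups if and only if $A$ and $B$ are $*$-isomorphic or $*$-anti-isomorphic.
\item[(c)] If $A$ and $B$ are prime and infinite-dimensional, then every abstract isomorphism $\varphi:\U(A)\to\U(B)$ has the form
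$$
\varphi(u)=\chi(u)\,\Pi(u),
$$
where $\Pi:A\to B$ is a linear or conjugate-linear $*$-isomorphism and $\chi:\U(A)\to\mathbb T$ is an abstract homomorphism.
\end{enumerate}
\end{bigtheorem}

The new point in Theorem~\ref{dye} is the continuity. Once that is known, we recover the algebra by means of a theorem of Bre\v sar~\cite{Br}, following the route of~\cite{CR}.

A compact group is {\it pronilpotent} if all its Lie quotients, including the finite ones, are nilpotent.

\begin{bigtheorem}\label{compact}
Let $G$ be a compact metrizable group.
\begin{enumerate}
\item[(a)] Every abstract epimorphism with closed kernel from a completely metrizable or locally compact group onto $G$ is continuous modulo a pronilpotent closed normal subgroup.
\item[(b)] Suppose that $G$ has no nontrivial pronilpotent closed normal subgroup. Then its topology is the only Polish and the only $\sigma$-compact locally compact group topology on $G$. It is contained in the topology of every bi-invariant metric on $G$.
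\end{enumerate}
\end{bigtheorem}

The last theorem decides the uniqueness question for free groups of countably infinite rank. It also shows that the word ``pronilpotent'' in Theorem~\ref{compact} cannot be improved.

\begin{bigtheorem}\label{free}
Let $\mathcal C$ be a class of finite groups closed under subgroups, quotients and extensions, and let $F$ be the free pro-$\mathcal C$ group of countably infinite rank.
\begin{enumerate}
\item[(a)] If $\mathcal C$ contains groups of two different prime orders, then $F$ has only one Polish group topology. In particular, all automorphisms of $F$ are continuous.
\item[(b)] If $\mathcal C$ is the class of finite $p$-groups, then $F$ has $2^{2^{\aleph_0}}$ profinite group topologies. Moreover, $F$ has an automorphism $\varphi$ such that the smallest closed normal subgroup modulo which $\varphi$ is continuous maps continuously onto every metrizable pro-$p$ group.
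\end{enumerate}
\end{bigtheorem}

\begin{remark}
The invariant metric and the closed kernel are both needed in Theorem~\ref{main}. The simple group $\operatorname{PSL}_2(\mathbb C)$ has discontinuous automorphisms, and a free ultrafilter on $\mathbb N$ defines a discontinuous epimorphism $\operatorname{Alt}(5)^{\mathbb N}\to\operatorname{Alt}(5)$; compare~\cite[Section 1]{BHK}. On the other hand, being Fitting-free is not necessary for uniqueness. Thus Theorem~\ref{main} does not contain the results of~\cite{GP,BHK} on finitely generated pro-$p$ groups.
\end{remark}

\noindent
{\bf Problem 1.} {\it Does Theorem~\ref{dye}(b) hold for nonseparable algebras?}

\medskip

Section~\ref{prelim} collects background, and Section~\ref{nested} constructs the nested systems. We prove Theorem~\ref{length} in Section~\ref{proofB} and Theorem~\ref{main} in Section~\ref{proofA}. Unitary groups are treated in Section~\ref{unitary} and compact groups in Section~\ref{cpt}. Section~\ref{appl} gives an application to dense normal subgroups.

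\section{Hypocentral groups and invariant length functions}\label{prelim}

We write $[x,y]=x^{-1}y^{-1}xy$. For subgroups $L$ and $S$, the abstract subgroup generated by all $[x,y]$ with $x\in L$ and $y\in S$ is denoted by $[L,S]$. The symbol $X^k$ always means a Cartesian power of the set $X$.

\subsection{Hypocentral groups}
The lower central series of $S$ is defined by $\gamma_1=S$, $\gamma_{\alpha+1}=[\gamma_\alpha,S]$, and $\gamma_\lambda=\bigcap_{\alpha<\lambda}\gamma_\alpha$ for limit ordinals $\lambda$. Residually nilpotent groups are hypocentral, since they satisfy $\gamma_\omega=1$.

\begin{lemma}\label{hypo}
A group $S$ is hypocentral if and only if it has no nontrivial subgroup $L$ with $L\leqslant[L,S]$.
\end{lemma}

\begin{proof}
If $L\leqslant[L,S]$, then $L\leqslant\gamma_\alpha$ for all $\alpha$ by transfinite induction. Conversely, the series stabilizes at some term $L$, and this term satisfies $L=[L,S]$.
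\end{proof}

\subsection{Invariant length functions}
Let $\ell$ be an invariant length function on a topological group $H$, and put $A_\varepsilon=\{x\in H\mid\ell(x)<\varepsilon\}$. The sets $\overline{A_\varepsilon}$ are symmetric and conjugation-invariant, and $\overline{A_\varepsilon}\cdot\overline{A_\varepsilon}\subseteq\overline{A_{2\varepsilon}}$. Hence $N_\ell$ is a closed normal subgroup of $H$. It contains the normal subgroup $\overline{K_\ell}$.

The commutator $[x,a]$ is a product of conjugates of $x^{-1}$ and $x$, and also a product of conjugates of $a^{-1}$ and $a$. Therefore
\begin{equation}\label{comm}
\ell\bigl([x,a]^{\pm1}\bigr)\leqslant 2\min\{\ell(x),\ell(a)\}.
\end{equation}

\subsection{The separating subgroup}
For a homomorphism $\varphi:H\to G$ of topological groups we set
$$
\Sep(\varphi)=\bigcap_V\overline{\varphi(V)},
$$
where $V$ runs over the identity neighborhoods of $H$. The next lemma is a version of the closed graph theorem; see~\cite{Pe} and~\cite[Section 2]{RS}. We include the proof, since we do not assume that $H$ is Polish.

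\begin{lemma}\label{sep}
Let $H$ be a topological group that is a Baire space, and let $G$ be a separable group with a complete bi-invariant metric $d$. Let $\varphi:H\to G$ be an abstract epimorphism, and put $\ell(x)=d(\varphi(x),1)$. Then
\begin{enumerate}
\item[(a)] $\varphi^{-1}(\Sep(\varphi))=N_\ell$;
\item[(b)] $\Sep(\varphi)$ is the smallest closed normal subgroup of $G$ modulo which $\varphi$ is continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\varphi(x)\in\Sep(\varphi)$ if and only if for all $V$ and $\varepsilon$ there is $v\in V$ with $\ell(xv^{-1})<\varepsilon$. This says that $x\in\overline{A_\varepsilon}$ for all $\varepsilon$.

(b) By (a) and surjectivity, the closed set $\Sep(\varphi)=\varphi(N_\ell)$ is a normal subgroup. Since $G$ is separable, countably many translates of $A_{\varepsilon/2}$ cover $H$. So $\overline{A_{\varepsilon/2}}$ has nonempty interior, and $\overline{A_\varepsilon}$ is an identity neighborhood for every $\varepsilon>0$.

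Let $x_0\in\overline{A_\varepsilon}$ and put $\delta_n=2^{-n}\varepsilon$. Given $x_n\in\overline{A_{\delta_n}}$, choose $a_n\in A_{\delta_n}$ in the neighborhood $x_n\overline{A_{\delta_{n+1}}}$ of $x_n$. Then $x_{n+1}=a_n^{-1}x_n$ lies in $\overline{A_{\delta_{n+1}}}$, and $d(\varphi(x_n),\varphi(x_{n+1}))<\delta_n$. Hence $\varphi(x_n)$ converges to some $s\in G$ with $d(\varphi(x_0),s)<2\varepsilon$. For every identity neighborhood $V$ we have $x_n\in A_{\delta_n}V$, so $d(\varphi(x_n),\varphi(V))<\delta_n$. It follows that $s\in\Sep(\varphi)$. Thus $\varphi$ maps $\overline{A_\varepsilon}$ into the $2\varepsilon$-neighborhood of $\Sep(\varphi)$, which proves continuity modulo $\Sep(\varphi)$.

Finally, if $q:G\to G/R$ is a quotient map and $q\varphi$ is continuous, then $q(\Sep(\varphi))\subseteq\bigcap_V\overline{q\varphi(V)}=1$.
\end{proof}

\section{Nested systems of commutators}\label{nested}

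\begin{definition}
Let $K$ and $A$ be subsets of a group $H$. A map $f:H^m\to H^k$ is a {\it commutator map with constants in $K$ and coefficients in $A$} if its $i$-th coordinate has the form
$$
f(x_1,\dots,x_m)_i=c_i\prod_{j=m_{i-1}+1}^{m_i}[x_j,a_j]^{e_j}\qquad(i=1,\dots,k),
$$
where $0=m_0<m_1<\dots<m_k=m$, $c_i\in K$, $a_j\in A$ and $e_j=\pm1$.
\end{definition}

Note that each variable occurs in exactly one commutator.

\begin{proposition}\label{system}
Let $H$ be a completely metrizable or locally compact group. Let $K,L,S$ be subgroups of $H$ with $L\subseteq\overline{K[L,S]}$, and let $A_\varepsilon$, $\varepsilon>0$, be subsets of $H$ with $S\subseteq\overline{A_\varepsilon}$. Let $\mathcal O$ be an open subset of $H$ that meets $L$.

Then there exist natural numbers $k_1=1,k_2,k_3,\dots$, tuples $w_n\in H^{k_n}$, and commutator maps $f_n:H^{k_{n+1}}\to H^{k_n}$ such that
\begin{enumerate}
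\item[(1)] $w_1\in\mathcal O$, and $w_n=f_n(w_{n+1})$ for all $n$;
\item[(2)] $f_n$ has constants in $K$ and coefficients in $A_{\varepsilon_n}$, where $\varepsilon_n=4^{-n}/k_{n+1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $H$ is completely metrizable, we fix a complete compatible metric on each $H^k$. Together with the maps $f_n$ we construct open sets $\mathcal O_n\subseteq H^{k_n}$ and points $y_n\in\mathcal O_n\cap L^{k_n}$. We start with $\mathcal O_1=\mathcal O$ and any $y_1\in\mathcal O\cap L$.

\medskip

\noindent{\bf Step $\boldsymbol n$.} Suppose that $\mathcal O_n$, $y_n$ and $f_1,\dots,f_{n-1}$ have been chosen. Since $L\subseteq\overline{K[L,S]}$, the set $\mathcal O_n$ contains a tuple with all coordinates in $K[L,S]$. Write each coordinate as an element of $K$ times a nonempty product of factors $[y,s]^{\pm1}$ with $y\in L$ and $s\in S$. Let $k_{n+1}$ be the total number of these factors, and let $y_{n+1}\in L^{k_{n+1}}$ be the list of their first entries. We obtain a commutator map with constants in $K$ and coefficients in $S$ that sends $y_{n+1}$ into $\mathcal O_n$.

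The number $\varepsilon_n$ is now determined. The value of our map at $y_{n+1}$ depends continuously on the coefficients, and $S\subseteq\overline{A_{\varepsilon_n}}$. So we can move the coefficients into $A_{\varepsilon_n}$ and obtain a commutator map $f_n$ satisfying (2) and $f_n(y_{n+1})\in\mathcal O_n$.

Choose an open neighborhood $\mathcal O_{n+1}$ of $y_{n+1}$ such that
\begin{equation}\label{into}
f_n\bigl(\overline{\mathcal O_{n+1}}\bigr)\subseteq\mathcal O_n.
\end{equation}
In the completely metrizable case we take it so small that
\begin{equation}\label{diam}
\operatorname{diam}\,(f_r\circ\dots\circ f_n)(\mathcal O_{n+1})\leqslant2^{-n}\qquad(r=1,\dots,n).
\end{equation}
In the locally compact case we take it with compact closure. This completes Step~$n$.

\medskip

It remains to find the tuples $w_n$.

\medskip

{\bf (a)} Let $H$ be completely metrizable. For $n\geqslant r$ put
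$$
w_{r,n}=(f_r\circ\dots\circ f_n)(y_{n+1})\in\mathcal O_r.
$$
If $m\geqslant n$, then by~\eqref{into} both $w_{r,n}$ and $w_{r,m}$ lie in $(f_r\circ\dots\circ f_n)(\mathcal O_{n+1})$. By~\eqref{diam}, the sequence $(w_{r,n})_{n\geqslant r}$ is Cauchy. Let $w_r\in\overline{\mathcal O_r}$ be its limit. The equations $w_{r,n}=f_r(w_{r+1,n})$ for $n>r$ give $w_r=f_r(w_{r+1})$. Finally, $w_1=f_1(w_2)\in\mathcal O_1$ by~\eqref{into}.

\medskip

{\bf (b)} Let $H$ be locally compact. By~\eqref{into}, the sets $\overline{\mathcal O_n}$, $n\geqslant2$, and the maps $f_n$ form an inverse sequence of nonempty compact Hausdorff spaces. Take a point $(w_n)_{n\geqslant2}$ of its limit and put $w_1=f_1(w_2)\in\mathcal O_1$.
\end{proof}

As a first consequence, closures may be inserted in the criterion of Lemma~\ref{hypo}. This will let us test hypocentrality in one topology after proving it in another.

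\begin{corollary}\label{transfer}
Let $S$ be a completely metrizable or locally compact group. If $S$ has a nontrivial subgroup $L$ with $L\subseteq\overline{[L,S]}$, then $S$ is not hypocentral.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{system} with $H=A_\varepsilon=S$, $K=1$ and $\mathcal O=S\setminus\{1\}$. Let $L_0$ be the subgroup generated by the coordinates of all the tuples $w_n$. Then $L_0\neq1$, and the equations $w_n=f_n(w_{n+1})$ show that $L_0\leqslant[L_0,S]$. Now use Lemma~\ref{hypo}.
\end{proof}

\section{Proof of Theorem~\ref{length}}\label{proofB}

Suppose that $L\subseteq\overline{K_\ell[L,N_\ell]}$ and that $L\not\subseteq\overline{K_\ell}$. We apply Proposition~\ref{system} with
$$
K=K_\ell,\qquad S=N_\ell,\qquad A_\varepsilon=\{x\in H\mid\ell(x)<\varepsilon\},\qquad\mathcal O=H\setminus\overline{K_\ell}.
$$
Let $|w_n|$ be the sum of the lengths of the coordinates of $w_n$. The constants of $f_n$ have length zero, its $k_{n+1}$ coefficients have length less than $\varepsilon_n$, and each variable occurs in one commutator. So~\eqref{comm} gives the two estimates
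$$
|w_n|\leqslant2\,|w_{n+1}|\qquad\text{and}\qquad|w_n|\leqslant2k_{n+1}\varepsilon_n=2\cdot4^{-n}.
$$
Using the first one $n-1$ times and then the second one, we get
$$
\ell(w_1)=|w_1|\leqslant2^{n-1}|w_n|\leqslant2^{-n}
$$
for every $n$. Hence $w_1\in K_\ell$, which contradicts $w_1\in\mathcal O$. This proves the first assertion.

For the second one, put $Q=N_\ell/\overline{K_\ell}$ and let $M$ be a subgroup of $Q$ with $M\leqslant[M,Q]$. Its preimage $L$ in $N_\ell$ satisfies
$$
L\subseteq\overline{K_\ell}\,[L,N_\ell]\subseteq\overline{K_\ell[L,N_\ell]}.
$$
By the first assertion $M=1$. So $Q$ is hypocentral by Lemma~\ref{hypo}.\hfill$\Box$

\section{Proof of Theorem~\ref{main}}\label{proofA}

Let $d$ be a complete bi-invariant metric on $G$, and put $\ell(x)=d(\varphi(x),1)$. Then $K_\ell=\ker\varphi$ is closed. Since $H$ is a Baire space, Lemma~\ref{sep} shows that $\varphi$ is continuous modulo the closed normal subgroup $\Sep(\varphi)$. It also shows that $\Sep(\varphi)$ is abstractly isomorphic to $N_\ell/K_\ell$. This group is hypocentral by Theorem~\ref{length}.

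Suppose that $G$ is Fitting-free. Then $\Sep(\varphi)=1$, so $\varphi$ is continuous. In particular, if $\mathcal T$ is any Polish group topology on $G$, then the identity map $(G,\mathcal T)\to G$ is continuous. By the open mapping theorem for Polish groups~\cite[Section 2]{RS}, it is a homeomorphism.

Finally, let $G$ be non-abelian and topologically simple. Then $G=\overline{[G,G]}$, so $G$ is not hypocentral by Corollary~\ref{transfer}. Hence $G$ is Fitting-free.\hfill$\Box$

\begin{remark}\label{sigma}
If $G$ is Fitting-free and $H$ is $\sigma$-compact and locally compact, then $\varphi$ is also open. Indeed, let $V$ be a compact identity neighborhood in $H$. Countably many translates of the compact set $\varphi(V)$ cover $G$. So $\varphi(V)$ has nonempty interior, and $\varphi(V^{-1}V)$ is an identity neighborhood.
\end{remark}

\section{Isomorphisms between unitary groups}\label{unitary}

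Let $A$ be a separable unital C*-algebra. The metric $\|u-v\|$ makes $\U(A)$ a Polish SIN group, and so $\PU(A)$ is one as well. Since unitaries span $A$, the center $Z$ of $\U(A)$ consists of the central unitaries of $A$. We write $\mathfrak u(A)$ for the real Banach space of skew-adjoint elements of $A$.

\subsection{Normal subgroups}
Closed normal subgroups of unitary groups are studied in depth in~\cite{Ro}. We need only the following statement, which has a short direct proof.

\begin{proposition}\label{PUfree}
The group $\PU(A)$ is Fitting-free.
\end{proposition}

\begin{proof}
Let $S$ be the preimage in $\U(A)$ of a nontrivial closed normal subgroup of $\PU(A)$. Choose $u\in S\setminus Z$ and put $T(X)=u^{-1}Xu$. Then $T$ is a linear isometry of $\mathfrak u(A)$ and $T\neq1$. Let $E\neq0$ be the closure of $(T-1)\mathfrak u(A)$. It is invariant under $T$.

\medskip

{\bf Claim.} The subspace $(T-1)E$ is dense in $E$.

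\medskip

The means $M_n=\frac1n(1+T+\dots+T^{n-1})$ are contractions, and $\|M_n(T-1)\|\leqslant2/n$. Hence $M_nX\to0$ for all $X\in E$. On the other hand, $M_n-1$ is the product of $T-1$ and a polynomial in $T$, so $X-M_nX\in(T-1)E$. This proves the claim.

\medskip

For $X\in\mathfrak u(A)$ we have $[e^X,u]=e^{-X}e^{TX}$. The Lie product formula gives
\begin{equation}\label{lie}
e^{(T-1)X}=\lim_{n\to\infty}\,[e^{X/n},u]^n.
\end{equation}
Let $L$ be the subgroup generated by all $e^Y$ with $Y\in E$. It is nontrivial. Since $S$ is closed and normal, \eqref{lie} shows that $L\leqslant S$. If we take $X\in E$ in~\eqref{lie} and use the claim, we get $L\subseteq\overline{[L,S]}$. In particular $[L,S]\neq1$, so $L\not\leqslant Z$.

The image $L'$ of $L$ in $S'=S/Z$ is therefore nontrivial and satisfies $L'\subseteq\overline{[L',S']}$. By Corollary~\ref{transfer}, $S'$ is not hypocentral.
\end{proof}

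\begin{remark}
The same proof applies to a finite von Neumann algebra with separable predual, whose unitary group is a Polish SIN group in the strong operator topology. So the quotient of this group by its center has only one Polish group topology. For II$_1$ factors this is the result of~\cite{DT} mentioned in the introduction.
\end{remark}

\subsection{Preparation for the proof of Theorem~\ref{dye}}
We use the following known facts.

\begin{enumerate}
\item[(F1)] A unital prime C*-algebra has center $\mathbb C1$ and is centrally closed, that is, its extended centroid is $\mathbb C$; see~\cite[Section 2.2]{AM}. By Posner's theorem, such an algebra satisfies no polynomial identity unless it is finite-dimensional.

\smallskip

\item[(F2)] (Bre\v sar~\cite[Theorem 2]{Br}.) Let $A$ and $B$ be centrally closed prime algebras over $\mathbb C$, neither of which satisfies the standard identity of degree~$4$. Let $\theta:A\to B$ be a linear bijection such that $\theta(x)$ commutes with $\theta(x^2)$ for all $x$. Then $\theta=c\pi+f$, where $c\in\mathbb C\setminus\{0\}$, $\pi:A\to B$ is an algebra isomorphism or anti-isomorphism, and $f$ is a linear map into the center of $B$.

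\smallskip

\item[(F3)] (Wintner--Wielandt.) In a unital Banach algebra, an element $xy-yx$ is never a nonzero scalar.

\smallskip

\item[(F4)] If $A$ has center $\mathbb C1$, then $\PU(A)=\U(A)/\mathbb T$ is a real Banach--Lie group with Lie algebra $\mathfrak u(A)/i\mathbb R1$. Continuous homomorphisms between real Banach--Lie groups are analytic. See~\cite[Chapter III, \S\S1, 3 and 8]{Bo}.
\end{enumerate}

Spectra are nonempty and compact. Hence we also have:

\begin{enumerate}
\item[(F5)] Two elements of a unital Banach algebra that have the same spectrum and differ by a scalar are equal.
\end{enumerate}

\subsection{Proof of Theorem~\ref{dye}}
Part (a) follows from Theorem~\ref{main} and Proposition~\ref{PUfree}.

Let $A$ and $B$ be prime, and let $\varphi:\U(A)\to\U(B)$ be an abstract isomorphism. We write $x\equiv y$ if $x-y$ is a scalar.

\medskip

\noindent{\bf Step 1. A linear map.}
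The map $\varphi$ preserves centers, so it induces an isomorphism $\PU(A)\to\PU(B)$. By (a), this isomorphism is a homeomorphism. By (F4), its derivative is an isomorphism of Lie algebras $\mathfrak u(A)/i\mathbb R1\to\mathfrak u(B)/i\mathbb R1$.

Lift the derivative to a real-linear bijection $\theta:\mathfrak u(A)\to\mathfrak u(B)$ with $\theta(i1)=i1$, and extend $\theta$ to a complex-linear bijection $A\to B$. Then
\begin{gather}
\varphi(e^X)\in\mathbb T\,e^{\theta(X)}\qquad(X\in\mathfrak u(A)),\label{exp}\\
\theta(x^*)=\theta(x)^*,\qquad\theta(xy-yx)\equiv\theta(x)\theta(y)-\theta(y)\theta(x)\qquad(x,y\in A).\label{bracket}
\end{gather}
In particular $\dim A=\dim B$. If this dimension is finite, then $A$ and $B$ are matrix algebras of the same size. From now on we assume that it is infinite.

\medskip

\noindent{\bf Step 2. An isomorphism of algebras.}
By~\eqref{bracket} and (F3), $\theta$ maps commuting elements to commuting elements. So (F1) and (F2) give
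$$
\theta(x)\equiv c\,\pi(x),
$$
where $c\neq0$ and $\pi$ is an isomorphism or an anti-isomorphism. Put $\eta=1$ in the first case and $\eta=-1$ in the second. Then~\eqref{bracket} yields
$$
c\,\pi(xy-yx)\equiv\eta c^2\,\pi(xy-yx).
$$
The algebra $A$ is not commutative, so by (F3) some $xy-yx$ is not a scalar. Hence $c=\eta$.

Since $c$ is real, \eqref{bracket} also gives $\pi(x^*)^*\equiv\pi(x)$. Both sides have the same spectrum as $x$, so they are equal by (F5). Thus $\pi$ is a $*$-isomorphism or a $*$-anti-isomorphism.

Put $\Pi=\pi$ if $\eta=1$, and $\Pi(x)=\pi(x)^*$ if $\eta=-1$. Then $\Pi$ is a linear or conjugate-linear $*$-isomorphism, and in particular it is isometric. For $X\in\mathfrak u(A)$ we have $\Pi(X)=\eta\,\pi(X)\equiv\theta(X)$, and the scalar $\Pi(X)-\theta(X)$ is skew-adjoint. So~\eqref{exp} becomes
\begin{equation}\label{expPi}
\varphi(e^X)\in\mathbb T\,\Pi(e^X)\qquad(X\in\mathfrak u(A)).
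\end{equation}

\medskip

\noindent{\bf Step 3. Arbitrary unitaries.}
Let $\beta=\Pi^{-1}\circ\varphi$. This is an automorphism of $\U(A)$, and $\beta(e^X)\in\mathbb Te^X$ by~\eqref{expPi}. Fix $u\in\U(A)$ and put $v=u^{-1}\beta(u)$. Applying $\beta$ to the identity $ue^{tX}u^{-1}=e^{t\,uXu^{-1}}$, we obtain
$$
ve^{tX}v^{-1}e^{-tX}\in\mathbb T\qquad(t\in\mathbb R,\ X\in\mathfrak u(A)).
$$
Differentiation at $t=0$ gives $vXv^{-1}\equiv X$, and hence $vXv^{-1}=X$ by (F5). So $v$ is central, that is, $v\in\mathbb T$.

It follows that $\chi(u)=\varphi(u)\Pi(u)^{-1}$ lies in $\mathbb T$ for every $u$. As $\mathbb T$ is central, $\chi$ is a homomorphism. This proves (c) and the ``only if'' part of (b).

Conversely, a $*$-isomorphism restricts to an isomorphism of unitary groups, and a $*$-anti-isomorphism $\pi$ gives the isomorphism $u\mapsto\pi(u)^*$.\hfill$\Box$

\section{Isomorphisms onto compact groups}\label{cpt}

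\subsection{Proof of Theorem~\ref{compact}}

\begin{lemma}\label{pronil}
A compact group is hypocentral if and only if it is pronilpotent.
\end{lemma}

\begin{proof}
Let $S$ be a compact group. By the Peter--Weyl theorem, every identity neighborhood of $S$ contains the kernel of a continuous epimorphism onto a Lie group. So if $S$ is pronilpotent, then it is residually nilpotent and hence hypocentral.

For the converse, put $S_1=S$, $S_{n+1}=\overline{[S_n,S]}$ and $L=\bigcap_nS_n$. Let $\rho:S\to Q$ be a continuous epimorphism onto a Lie group, and define $Q_n$ in the same way. By compactness, $\rho(S_n)=Q_n$ and $\rho(L)=\bigcap_nQ_n$. A descending chain of closed subgroups of $Q$ stabilizes, so $\rho(L)=Q_r=Q_{r+1}$ for some $r$. Therefore
$$
\rho\bigl(\overline{[L,S]}\bigr)=\overline{[Q_r,Q]}=\rho(L).
$$
This holds for $\rho$ with arbitrarily small kernels, so $L=\overline{[L,S]}$. If $S$ is hypocentral, then $L=1$ by Corollary~\ref{transfer}. Hence $Q_r=1$, and $Q$ is nilpotent.
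\end{proof}

A compact metrizable group is a Polish SIN group. So part (a) of Theorem~\ref{compact} follows from Theorem~\ref{main} and Lemma~\ref{pronil}. In part (b) the group $G$ is Fitting-free, and the uniqueness statements follow from Theorem~\ref{main} and Remark~\ref{sigma}.

Let $d$ be any bi-invariant metric on the abstract group $G$, and put $\ell(x)=d(x,1)$. Then $K_\ell=1$, so the closed normal subgroup $N_\ell$ is hypocentral by Theorem~\ref{length}. Hence $N_\ell=1$. By compactness, every identity neighborhood of $G$ contains one of the sets $\{x\mid\ell(x)<\varepsilon\}$.\hfill$\Box$

\subsection{Proof of Theorem~\ref{free}(a)}
The group $F$ has a countably infinite basis converging to~$1$. Every map from this basis to a pro-$\mathcal C$ group that converges to $1$ extends uniquely to a continuous homomorphism; see~\cite[Section 3.3]{RZ}.

By Theorem~\ref{compact}, it suffices to show that $F$ has no nontrivial pronilpotent closed normal subgroup. Suppose that it has one. Passing to a Sylow subgroup, we get a nontrivial closed normal pro-$p$ subgroup $P$ of $F$. Choose a continuous epimorphism $\rho:F\to Q$ onto a finite group with $\rho(P)\neq1$, and a prime $q\neq p$ with $\mathbb Z/q\mathbb Z\in\mathcal C$. Let $R=\mathbb F_q[Q]$ be the regular module. The group $W=R\rtimes Q$ belongs to $\mathcal C$.

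The kernel of $\rho$ contains some basis element $y$. Send $y$ to a generator of the module $R$, and send every other basis element $x$ to $\rho(x)\in Q\leqslant W$. This defines a continuous epimorphism $F\to W$ that lifts $\rho$. The image of $P$ is a normal $p$-subgroup of $W$, so it centralizes the normal $q$-subgroup $R$. Since $Q$ acts faithfully on $R$, we get $\rho(P)=1$, a contradiction.\hfill$\Box$

\subsection{Proof of Theorem~\ref{free}(b)}
The construction was suggested by Read's exotic Fr\'echet topology on a power series algebra in infinitely many variables~\cite{Re}.

We write the basis of the free pro-$p$ group $F$ as $\{x_j\mid j\in\mathbb N\}\cup\{y_{i,j}\mid i,j\in\mathbb N\}$. Let $M$ be the closed normal subgroup generated by all $x_j$. Put
$$
M_0=F,\qquad M_1=M,\qquad M_{n+1}=\overline{[M_n,M]}\quad(n\geqslant1).
$$
These are closed normal subgroups of $F$. Their intersection is trivial because $M$ is a pro-$p$ group. Hence $F=\varprojlim F/M_n$.

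For $i\in\mathbb N$, let $\alpha_i$ be the continuous endomorphism of $F$ that sends $y_{i,j}$ to $y_{i,j}x_j$ for all $j$ and fixes all other basis elements.

\medskip

{\bf Claim 1.} For all $n\geqslant0$ and $g\in M_n$ we have $\alpha_i(g)\in gM_{n+1}$.

\begin{proof}
It suffices to check this on topological generators of $M_n$. For $n=0$ it is clear. For $n=1$, let $h\in F$ and write $\alpha_i(h)=hm$ with $m\in M$. Then $\alpha_i(h^{-1}x_jh)=m^{-1}(h^{-1}x_jh)m$, which equals $h^{-1}x_jh$ modulo $M_2$.

Suppose that the claim holds for some $n\geqslant1$, and let $g\in M_n$ and $m\in M$. Then $\alpha_i([g,m])=[gg',mm']$ with $g'\in M_{n+1}$ and $m'\in M_2$. Both $[M_{n+1},M]$ and $[M_n,M_2]$ lie in $M_{n+2}$. So this commutator equals $[g,m]$ modulo $M_{n+2}$.
\end{proof}

Let $\mathcal U$ be a free ultrafilter on $\mathbb N$. Since $F$ is compact, we can define an abstract endomorphism of $F$ by
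$$
\varphi_{\mathcal U}(g)=\lim_{i\to\mathcal U}\alpha_i(g).
$$
The cosets $gM_{n+1}$ are closed, so Claim 1 holds for $\varphi_{\mathcal U}$ as well. Thus $\varphi_{\mathcal U}$ induces the identity on every factor $M_n/M_{n+1}$, and therefore an automorphism of every $F/M_n$. Passing to the inverse limit, we see that $\varphi_{\mathcal U}$ is an automorphism of $F$.

For $I\subseteq\mathbb N$ and $j\in\mathbb N$, let $z_{I,j}=\prod_{i\in I}y_{i,j}$, with the factors in increasing order of~$i$. The product converges because its factors tend to $1$.

\medskip

{\bf Claim 2.} We have $\varphi_{\mathcal U}(z_{I,j})=z_{I,j}x_j$ if $I\in\mathcal U$, and $\varphi_{\mathcal U}(z_{I,j})=z_{I,j}$ otherwise.

\begin{proof}
If $i\notin I$, then $\alpha_i$ fixes $z_{I,j}$. If $i\in I$, then
$$
\alpha_i(z_{I,j})=z_{I\cap[1,i],\,j}\cdot x_j\cdot z_{I\cap(i,\infty),\,j},
$$
and this tends to $z_{I,j}x_j$ as $i\to\infty$.
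\end{proof}

Take $I_n=\{n,n+1,\dots\}$. Then $z_{I_n,j}\to1$, while $\varphi_{\mathcal U}(z_{I_n,j})\to x_j$. So every $x_j$ lies in $\Sep(\varphi_{\mathcal U})$. Since $\varphi_{\mathcal U}$ is the identity modulo $M$, Lemma~\ref{sep} shows that $M$ is the smallest closed normal subgroup modulo which $\varphi_{\mathcal U}$ is continuous. The retraction that kills all $y_{i,j}$ maps $M$ onto the free pro-$p$ group with basis $\{x_j\}$. That group maps continuously onto every metrizable pro-$p$ group.

By Claim 2, different ultrafilters give different automorphisms. So $F$ has $2^{2^{\aleph_0}}$ automorphisms, of which at most $2^{\aleph_0}$ are continuous. The orbit of the topology of $F$ under the abstract automorphism group therefore consists of $2^{2^{\aleph_0}}$ profinite topologies. There cannot be more, since each profinite topology is determined by a family of at most $2^{\aleph_0}$ clopen subsets of $F$.\hfill$\Box$

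\begin{remark}
Take the direct product of these examples over all primes $p$. We get an automorphism of a metrizable profinite group whose separating subgroup maps continuously onto every metrizable pronilpotent profinite group. So, for profinite $G$, the pronilpotent groups in Theorem~\ref{compact}(a) cannot be replaced by a smaller class closed under continuous quotients.
\end{remark}

\section{An application to dense normal subgroups}\label{appl}

Theorem~\ref{length} also gives a statement of Baire type. The groups in it need not have an invariant metric, and the subgroups need not be Borel sets.

\begin{corollary}
Let $H$ be a completely metrizable or locally compact group with $H=\overline{[H,H]}$. Then the intersection of countably many dense normal subgroups of $H$ is dense.
\end{corollary}

\begin{proof}
If $N$ and $N'$ are dense normal subgroups, then $N\cap N'$ contains $[N,N']$, whose closure is $\overline{[H,H]}=H$. So we may assume that the given subgroups form a chain $H=N_1\geqslant N_2\geqslant\cdots$. The formula $\ell(x)=\inf\{1/n\mid x\in N_n\}$ defines an invariant length function with $K_\ell=\bigcap_nN_n$ and $N_\ell=H$. Theorem~\ref{length} with $L=H$ gives $\overline{K_\ell}=H$.
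\end{proof}

\end{document}
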